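\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.0in]{geometry}

\newcommand\R{{\mathbb{R}}}
\newcommand\C{{\mathbb{C}}}
\renewcommand\P{{\mathbf{P}}}
\newcommand\E{{\mathbf{E}}}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}
\newcommand\tr{\operatorname{trace}}
\newcommand\eps{{\varepsilon}}
\newcommand\CC{{\mathcal C}}
\newcommand\CD{{\mathcal D}}
\newcommand\CN{{\mathcal N}}
\newcommand\CP{{\mathcal P}}
\newcommand\CT{{\mathcal T}}
\newcommand\av[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Random projections and optimal delocalization for random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a lemma on the large projections of independent random vectors and apply it to the random $d$-regular graph on $n$ vertices. For every fixed $d\ge 3$, the following statements hold with high probability.
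\begin{itemize}
\item All unit eigenvectors, in the bulk and at the edge, have infinity norm $O(\sqrt{\log n/n})$. The second eigenvector attains this order.
\item The Kesten--McKay law holds, up to the edge, on all intervals that are expected to contain at least a large constant times $\log n$ eigenvalues.
\item The high level sets of bulk eigenvectors do not percolate.
\end{itemize}
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Projections of independent random vectors}

One way to bound a coordinate of an eigenvector of a random matrix is to remove a row and project it onto the eigenvectors of the minor. For a Wigner matrix the row has $n$ independent entries, and the length of the projection is strongly concentrated. Vu and Wang \cite{VW} used a weighted form of this fact to show that the bulk eigenvectors of a symmetric random $\pm1$ matrix have infinity norm $O(\sqrt{\log n/n})$.

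A row of the adjacency matrix of a graph of bounded degree has $O(1)$ non-zero entries, and no such concentration is available. We shall instead detach about $\log n$ edges at once. Each of them gives a random vector of which we know only the second moments. The next lemma says that no direction, even one chosen after seeing the vectors, has a large inner product with many of them.

\begin{lemma}[Projection lemma]\label{lem:proj}
Let $\ell\ge1$ be an integer and $0<\delta<1$. Let $\varphi$ be a random vector in $\C^N$. Suppose that there is an event $\mathcal F$ of probability at least $1-\delta$ for which the matrix $Q=\E\,\varphi\varphi^*\mathbf 1_{\mathcal F}$ satisfies
$$\|Q\|\le\delta,\qquad \tr Q\le\delta\ell .$$
Let $\varphi_1,\dots,\varphi_\ell$ be independent copies of $\varphi$. Then, with an absolute constant $C$,
$$\P\big(\text{some $\zeta$ with $\|\zeta\|\le1$ has $|\varphi_j^*\zeta|\ge1$ for at least $\ell/16$ indices $j$}\big)\le (C\delta^{1/64})^\ell .$$
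\end{lemma}

{\bf Notation.} The degree $d\ge3$ is fixed, $nd$ is even and $n$ is large. The letters $C,c$ denote positive constants that may change from line to line. Unless we say otherwise, they and the constants in $O(\cdot)$ and $\asymp$ depend only on $d$. We write $\|\cdot\|$ for the Euclidean and spectral norms, and $\|M\|_{\max}$ for the largest modulus of an entry of a matrix $M$.

\subsection{Norm of the eigenvectors of a random regular graph}

Let $A$ be the adjacency matrix of a uniformly random simple $d$-regular graph on $n$ vertices, with eigenvalues $d=\lambda_1\ge\dots\ge\lambda_n$. A uniformly random unit vector has infinity norm of order $\sqrt{\log n/n}$. Our main result is that no eigenvector of $A$ is more peaked than this, and that the bound cannot be lowered.

\begin{theorem}[Infinity norm of eigenvectors]\label{thm:main}
For every $d\ge3$ there are constants $C,c>0$ such that the following holds with probability $1-o(1)$.
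\begin{itemize}
\item (Upper bound) Every unit eigenvector $u$ of $A$ satisfies
$$\|u\|_\infty\le C\sqrt{\frac{\log n}{n}}.$$
\item (Lower bound) The unit eigenvector $u_2$ of $\lambda_2$ satisfies
$$\|u_2\|_\infty\ge c\sqrt{\frac{\log n}{n}}.$$
\end{itemize}
\end{theorem}

The infinity norm of the eigenvectors of random graphs was brought up by Dekel, Lee and Linial \cite{DLL} in connection with nodal domains. For Wigner matrices, Vu and Wang conjectured that their bound holds for all eigenvectors. This was proved by Benigni and Lopatto \cite{BL}; see Osman \cite{Os} for the limiting distribution. Regular graphs of growing degree were studied in \cite{DP,TVW,BKY}.

For fixed degree, Brooks and Lindenstrauss \cite{BrL} proved a weak form of delocalization for all graphs with few short cycles. Bauerschmidt, Huang and Yau \cite{BHY} obtained the bound $(\log n)^{C}/\sqrt n$, with a large exponent $C$, for random regular graphs of large fixed degree, and Huang and Yau \cite{HY} extended it to all $d\ge3$. To our knowledge this was the best bound available. The Gaussian limit theorems of Backhausz and Szegedy \cite{BS} and of He, Huang and Yau \cite{HHY} describe an eigenvector near a typical vertex, and do not bound its largest entry.

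Put $E_*=2\sqrt{d-1}$. We use one result from the literature on the spectrum of $A$. Huang, McKenzie and Yau \cite{HMY2} proved that $n^{2/3}(\lambda_2-E_*,\lambda_3-E_*)$ converges in law to a positive multiple of the two largest points of the Airy$_1$ process, and likewise at the lower edge. In particular, with probability $1-o(1)$,
\begin{equation}\label{eq:HMY}
|\lambda_2-E_*|\le n^{-0.66},\qquad |\lambda_n+E_*|\le n^{-0.66},\qquad \lambda_2-\lambda_3\ge n^{-0.67}.
\end{equation}
Without \eqref{eq:HMY}, we prove the upper bound with probability $1-O(n^{-0.9})$ for all eigenvalues of modulus at most $E_*+n^{-1/2}$. We need \eqref{eq:HMY} only to know that $\lambda_1$ is the sole remaining eigenvalue, and for the lower bound.

The proof also describes the set on which an eigenvector is large. Elon and Smilansky \cite{ES} predicted, from numerical experiments and a Gaussian model on the tree, that the level sets of the eigenvectors undergo a percolation transition. We establish that there is a subcritical phase.

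\begin{theorem}[Level sets]\label{thm:level}
For every $d\ge3$ and $\kappa>0$ there is $B>0$ such that the following holds with probability $1-O(n^{-0.9})$. If $u$ is a unit eigenvector of $A$ with eigenvalue in $[-E_*+\kappa,E_*-\kappa]$, then every connected component of $\{x:|u(x)|\ge B/\sqrt n\}$ has at most $\log n$ vertices.
\end{theorem}

\subsection{The local Kesten--McKay law}

The empirical distribution of the eigenvalues of $A$ converges to the Kesten--McKay law
$$\mu_d(dx)=\frac{d\sqrt{4(d-1)-x^2}}{2\pi(d^2-x^2)}\,dx,\qquad |x|\le E_* .$$
Let $N_I$ be the number of eigenvalues of $A$ in an interval $I$.

\begin{theorem}[Local Kesten--McKay law]\label{thm:local}
For every $d\ge3$ and $\delta>0$ there is $B>0$ such that, with probability $1-O(n^{-0.9})$,
$$|N_I-n\mu_d(I)|\le\delta\, n\mu_d(I)$$
for all intervals $I\subset[-E_*,E_*]$ with $n\mu_d(I)\ge B\log n$.
\end{theorem}

In the bulk this is the scale $\log n/n$ reached in \cite{VW} for Wigner matrices. For fixed degree, the law of \cite{HY} holds in the bulk on the scale $(\log n)^C/n$, and the rigidity theorem of \cite{HMY1} determines $N_I$ up to an error $n^{o(1)}$. The microscopic statistics at a fixed bulk energy were recently identified by He, Huang and Wang \cite{HHW}. We do not claim that $\log n$ is optimal in Theorem \ref{thm:local}, and we do not determine the best constant in Theorem \ref{thm:main}.

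The proofs use no earlier local law. To an approximate eigenvector we attach a function on directed edges that obeys a non-backtracking recursion, as in the Ihara--Bass formula \cite{Ba} and the work of Anantharaman \cite{An}. The recursion forces a single large value to spread. We show that it produces a subtree with $O(\log n)$ vertices, out of which lead $c\log n$ edges carrying large values of comparable size. There are only $n^{O(1)}$ such subtrees, and Lemma \ref{lem:proj} excludes all of them, provided that the Green function is close to that of the infinite tree on \emph{most} edges. Thus control of most entries of the Green function gives a bound on \emph{all} entries. Conversely, once all entries are bounded, switching two edges is enough to improve the control of most entries. The use of switchings to study the Green function comes from \cite{BKY,BHY,HY}.

\vskip2mm
{\it Structure of the paper.} Section \ref{sec:proj} contains the proof of Lemma \ref{lem:proj}. Section \ref{sec:prep} sets up the model and states our estimate for the Green function. The two implications just described occupy Sections \ref{sec:all} and \ref{sec:most}, and the second of these ends with the local law. The upper bound in Theorem \ref{thm:main} and Theorem \ref{thm:level} are deduced in Section \ref{sec:vec}. The lower bound is proved in the appendix.

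\section{Proof of Lemma \ref{lem:proj}}\label{sec:proj}

We replace the unknown vector $\zeta$ by a Gaussian vector, a device familiar from PAC-Bayesian margin bounds \cite{LS}. Let $\gamma\in\C^N$ be independent of the $\varphi_j$, with density proportional to $e^{-\ell\|\gamma\|^2}$. Put $s=\lceil\ell/64\rceil$, and let $\mathcal A$ be the set of $x\in\C^N$ such that $|\varphi_j^*x|\ge1$ for at least $s$ indices $j$.

Fix $\varphi_1,\dots,\varphi_\ell$ for which a vector $\zeta$ as in the lemma exists. If $|\varphi_j^*\zeta|\ge1$, then by symmetry $|\varphi_j^*(\zeta+\gamma)|\ge1$ with probability at least $1/2$. So with probability at least $1/3$ this happens for at least a quarter of these indices, and $\P_\gamma(\zeta+\gamma\in\mathcal A)\ge1/3$. The density of $\zeta+\gamma$ with respect to the law of $\gamma$ has second moment $e^{2\ell\|\zeta\|^2}$. By the Cauchy--Schwarz inequality, $\P_\gamma(\gamma\in\mathcal A)\ge e^{-2\ell}/9$.

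Now fix $\gamma$ instead. By Markov's inequality, $\P(|\varphi^*\gamma|\ge1)\le\delta+\gamma^*Q\gamma$. The probability in the lemma is therefore at most
$$9e^{2\ell}\,2^\ell\,\E(\delta+\gamma^*Q\gamma)^s\le 9e^{2\ell}\,2^\ell(2\delta)^s\,\E\exp\Big(\frac{\ell}{2\delta}\gamma^*Q\gamma\Big).$$
The last expectation equals $\det(1-Q/2\delta)^{-1}\le e^{\tr Q/\delta}\le e^\ell$. \qed

\section{Random regular graphs and the Green function}\label{sec:prep}

\subsection{The configuration model}

Attach $d$ half-edges to each of the $n$ vertices, and let $\pi$ be a uniformly random perfect matching of the $nd$ half-edges. Its pairs are the edges of a multigraph. This multigraph is simple with probability bounded away from zero, and is uniformly distributed when conditioned to be simple \cite{Bo}. Hence it suffices to work with $\pi$. Loops and double edges count as cycles, and a ball is always regarded as an induced subgraph.

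Set $R=\lfloor10^{-3}\log_d n\rfloor$. Let $\CT$ be the event that every ball of radius $R$ contains at most one cycle; this is the tangle-free condition of \cite{Bor}. Let $\CC$ be the event that at most $n^{0.05}$ vertices have a cycle in their ball of radius $4R$. Then
\begin{equation}\label{eq:cycles}
\P(\CT^c)=O(n^{-0.9}),\qquad \P(\CC^c)\le n^{-100}.
\end{equation}
Indeed, a ball of radius $r\le4R$ is exposed by revealing $O(d^r)$ edges, each of which closes a cycle in it with conditional probability $O(d^r/n)$. Thus $\P(\CT^c)=O(d^{4R}/n)$. If $\CC$ fails, there are $q=\lceil n^{0.04}\rceil$ disjoint balls of radius $4R$ containing cycles. This has probability at most $\binom nq(Cd^{8R}/n)^q\le 2^{-q}$.

Given half-edges $b$ and $a\notin\{b,\pi b\}$, to \emph{switch $b$ to $a$} means to replace the edges $\{b,\pi b\}$, $\{a,\pi a\}$ by $\{b,a\}$, $\{\pi b,\pi a\}$. If $a\in\{b,\pi b\}$, nothing is done. For fixed $b$ and uniformly random $a$ this is a symmetric Markov kernel, so it preserves the uniform measure.

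\subsection{The spectral parameter}

For $z=E+i\eta$ with $\eta>0$, let $g=g(z)$ be the root of $(d-1)g^2+zg+1=0$ in the upper half-plane. It is the Stieltjes transform of the semi-circle law on $[-E_*,E_*]$. Put
$$\rho=\Im g,\qquad k=n\eta\rho .$$
One should think of $k$ as the number of eigenvalues seen from $z$. Taking imaginary parts in $z=-1/g-(d-1)g$ gives
\begin{equation}\label{eq:modg}
|g|^{-2}=d-1+\eta/\rho .
\end{equation}
In particular $|g|\le(d-1)^{-1/2}$. Factoring the difference of squares, we also have
\begin{equation}\label{eq:stab}
|1-(d-1)g^2|\ge\rho .
\end{equation}
The Stieltjes transform of $\mu_d$ is $s_d=g/(1-g^2)$, and $\Im s_d\asymp\rho$. For bounded $z$ and $\kappa=||E|-E_*|$, the explicit formula for $g$ gives
\begin{equation}\label{eq:rho}
\rho\asymp\sqrt{\kappa+\eta}\quad\text{if }|E|\le E_*,\qquad \rho\asymp\eta/\sqrt{\kappa+\eta}\quad\text{if }|E|\ge E_* .
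\end{equation}

We work in the domain
$$\CD=\{z:\ |E|\le E_*+n^{-1/2},\quad k\ge C_0\log n,\quad \eta/\rho\le(\log n)^{-2/3}\}.$$
The large constant $C_0$ is fixed in Lemma \ref{lem:gap}; until then, no other constant depends on it. Both $\eta\rho$ and $\eta/\rho$ increase with $\eta$. So for each allowed $E$ the values of $\eta$ form an interval, with $k=C_0\log n$ at the bottom and $\eta/\rho=(\log n)^{-2/3}$ at the top. By \eqref{eq:rho}, $\eta/\rho\le C(n^{-1/4}+\rho)$. It follows that
\begin{equation}\label{eq:rholow}
\rho^2\ge cn^{-3/4}\quad\text{on }\CD,
\end{equation}
and that $\rho\ge c(\log n)^{-2/3}$ at the top. Fix an $n^{-4}$-net $\CN\subset\CD$ with $O(n^8)$ points.

\subsection{The non-backtracking recursion}

Write $h\sim h'$ if $h$ and $h'$ are distinct half-edges at the same vertex, and let $J$ be the $0$--$1$ matrix of this relation. Let $S$ be the $n\times nd$ incidence matrix of vertices and half-edges, and regard $\pi$ as a permutation matrix. Then
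$$A=S\pi S^T,\qquad J=S^TS-1,\qquad JS^T=(d-1)S^T,$$
and $J$ is invertible. If $v$ is a function on the vertices, $v(h)$ denotes its value at the vertex of $h$. Define $W=(1+g\pi)S^T$, that is,
$$(Wv)(h)=v(h)+g\,v(\pi h).$$
Since $|g|\le2^{-1/2}$, we have $\|v\|_\infty\le C\|Wv\|_\infty$. If $v$ is real, then $\Im (Wv)(h)=\rho\, v(\pi h)$, and so
\begin{equation}\label{eq:real}
|v(h)|+|v(\pi h)|\le 3|(Wv)(h)|/\rho .
\end{equation}
The quadratic equation for $g$ yields
\begin{equation}\label{eq:NB}
(1+gJ\pi)W=gS^T(A-z).
\end{equation}
In other words, $w=Wv$ satisfies
\begin{equation}\label{eq:rec}
w(h)=-g\sum_{h'\sim h}w(\pi h')+g\,\big((A-z)v\big)(h).
\end{equation}
We call the $d-1$ half-edges $\pi h'$, $h'\sim h$, the \emph{successors} of $h$.

Let $G=(A-z)^{-1}$, and define a symmetric matrix $K$, indexed by half-edges, by
\begin{equation}\label{eq:K}
WGW^T=g(1+g\pi)+g(1-g^2)K .
\end{equation}
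Multiplying on the left by $1+gJ\pi$ and using \eqref{eq:NB}, we find
\begin{equation}\label{eq:Krec}
K=J-gJ\pi K,\qquad\text{so that}\qquad K=(J^{-1}+g\pi)^{-1}.
\end{equation}
Primes will always refer to a second matching $\pi'$. With $\Theta=\pi'-\pi$,
\begin{equation}\label{eq:res}
K'=K-gK\Theta K'=K-gK\Theta K+g^2K\Theta K'\Theta K .
\end{equation}

Put $Y_h=K(h,h)$ and $Z_h=K(h,\pi h)$. Both would vanish on the infinite tree. Restricting \eqref{eq:K} to one edge shows that, if $h$ is at the vertex $x$,
\begin{equation}\label{eq:GK}
|G_{xx}-s_d|\le C(|Y_h|+|Y_{\pi h}|+|Z_h|).
\end{equation}
Let $\av{\cdot}$ denote the average over half-edges. We measure the distance from the tree by the two truncated averages
$$\Lambda^2=\Big\langle\min\Big(1,\frac{|Y_h|^2+|Z_h|^2}{\rho^2}\Big)\Big\rangle,\qquad \nu=\Big\langle\frac{Y_h}{\max(\rho,|Y_h|)}\Big\rangle .$$
Note that $|\nu|\le\Lambda$. Here is our estimate for the Green function.

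\begin{theorem}\label{thm:green}
For a suitable $C_0$, with probability $1-O(n^{-0.9})$ all $z\in\CD$ satisfy
\begin{equation}\label{eq:bounded}
\|G\|_{\max}\le C,\qquad \max_x\Im G_{xx}\le C\rho,
\end{equation}
and $\Lambda\le C(\log n/k)^{1/25}$.
\end{theorem}

By \eqref{eq:K} and the Ward identity $\|Ge_x\|^2=\Im G_{xx}/\eta$, the bounds \eqref{eq:bounded} imply
\begin{equation}\label{eq:ward}
\|K\|_{\max}\le C,\qquad \max_h\sum_{h'}|K(h,h')|^2\le C\rho/\eta .
\end{equation}

\begin{lemma}\label{lem:lip}
Let $z\in\CD$, and let $\pi,\pi'$ differ in at most $q$ edges. Then $|\Lambda^2-\Lambda'^2|+|\nu-\nu'|\le Cq/k$. If both matchings satisfy \eqref{eq:ward}, the bound improves to $Cq\rho/k$.
\end{lemma}

\begin{proof}
The matrix $K'-K=-gK\Theta K'$ has rank $O(q)$, and norm $O(1/\eta)$ by \eqref{eq:K}. So its trace norm is $O(q/\eta)$. Under \eqref{eq:ward} it is a sum of $O(q)$ rank one matrices of norm $O(\rho/\eta)$, and its trace norm is $O(q\rho/\eta)$. The trace norm bounds the sum of the moduli of the entries along any permutation. The functions averaged in $\Lambda^2$ and $\nu$ are $O(1/\rho)$-Lipschitz, and the half-edges with $\pi h\ne\pi'h$ contribute $O(q/n)$.
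\end{proof}

\section{From most entries to all entries}\label{sec:all}

Put $m=\lfloor R/d\rfloor$ and $\ell=\lfloor c_1m\rfloor$, where $c_1=c_1(d)>0$ is determined in the proof of Lemma \ref{lem:det}. Thus $m\asymp\ell\asymp\log n$.

Let $w$ be a function on half-edges. A \emph{fan of height $t$} for $w$ consists of a subtree of the graph with at most $dm$ vertices, together with $2\ell$ distinct half-edges $b_1,\dots,b_{2\ell}$ at its vertices, such that the partners $a_i=\pi b_i$ are at vertices outside the subtree and
$$t\le|w(a_i)|\le20d\,t\qquad\text{for all }i.$$
We first show that a large value of $w$ creates a high fan, and then that high fans are unlikely.

\subsection{Large values create fans}

Consider a rooted subtree of the graph. For a vertex $x$ other than the root, let $h_x$ be the half-edge at $x$ on the edge to its parent. At the root, choose for $h_x$ a half-edge not used by the subtree. We speak of a \emph{$t$-tree} if $|w(h_x)|\ge t$ for all its vertices $x$.

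\begin{lemma}\label{lem:det}
Assume that $\CT$ holds. Let $w=Wv$, where $|(A-z)v|\le\beta_1$ at one vertex $o$ and $|(A-z)v|\le\beta_0$ at all others. Let $\tau>0$, suppose that $w$ has no fan of height at least $\tau$, and put
$$t_0=10d(\tau+\beta_0+\beta_1/\sqrt m).$$
Then there is no $t_0$-tree with $m$ vertices, and $\|w\|_\infty\le C\sqrt m\,t_0$.
\end{lemma}

\begin{proof}
{\it Step 1.} We claim that if there is no $t$-tree with $m$ vertices, then
\begin{equation}\label{eq:spread}
\|w\|_\infty\le C\big(\sqrt m\,(t+\beta_0)+\beta_1\big).
\end{equation}
Call $h$ \emph{free} if the chains of successors of length at most $m$ that start from $h$ all end at different vertices. Let $h$ be free with $|w(h)|\ge t$. The maximal $t$-tree that starts from $h$ has fewer than $m$ vertices, and at most $(d-1)^j$ of them have depth $j$. Applying \eqref{eq:rec} at each of its vertices, we obtain
$$|w(h)|\le\beta_1+(dt+\beta_0)\sum_{j\ge0}(d-1)^{-j/2}\min\big((d-1)^j,m\big)\le\beta_1+C\sqrt m\,(t+\beta_0).$$
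So the bound in \eqref{eq:spread} holds at all free half-edges.

For an arbitrary $h$, iterate \eqref{eq:rec} a constant number $j\ge1$ of times. This expresses $w(h)$ through non-backtracking walks of length $j$ from the vertex $x$ of $h$, each with weight $(-g)^j$. If the ball of radius $R$ about $x$ has no cycle, all these walks end at free half-edges. Otherwise consider the union of its unique cycle and the shortest path from $x$ to that cycle. A walk that leaves this union ends at a free half-edge. A walk that stays in it is determined by its direction around the cycle and its number of complete turns, so there are at most $2j+2$ such walks. Choose $j$ with $(2j+2)2^{-j/2}\le1/2$. These walks then contribute at most $\|w\|_\infty/2$, and \eqref{eq:spread} follows.

{\it Step 2.} It remains to exclude a $t_0$-tree with $m$ vertices. If there is one, let $t\ge t_0$ be the largest number for which there is a $t$-tree $T_0$ with $m$ vertices. Every $2t$-tree has fewer than $m$ vertices. By Step 1, $\|w\|_\infty\le C\sqrt m\,t$.

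We grow a $t$-tree $T$ in rounds, starting from the root of $T_0$. In each round we add the first missing vertex of $T_0$ in breadth-first order, attached as in $T_0$. Then, as long as some $h_x$ with $x\in T$ has a successor $a$ at a vertex outside $T$ with $|w(a)|\ge2t$, we add that vertex through $a$. A round adds one vertex and at most $d-1$ trees that are $2t$-trees. We stop after the first round at the end of which $|T|\ge m$. Then $m\le|T|\le dm$, and all successors outside $T$ have $|w|<2t$.

By $\CT$, the vertices of $T$ span at most one edge that is not in $T$. Call its endpoints and the vertex $o$ \emph{exceptional}. Write $p_x=|w(h_x)|\ge t$. If $x\in T$ is not exceptional, each successor of $h_x$ either is $h_y$ for a child $y$ or lies outside $T$. Moreover, by \eqref{eq:rec} and $\beta_0\le t/10$,
\begin{equation}\label{eq:grow}
\sum_{a\text{ successor of }h_x}|w(a)|\ge0.9\sqrt{d-1}\,p_x\ge1.2\,p_x .
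\end{equation}
Call $x$ \emph{open} if $h_x$ has a successor $a$ outside $T$ with $|w(a)|\ge t/(10d)$, and let $N$ be the number of open vertices. By \eqref{eq:grow}, a childless vertex is open or exceptional. Hence at most $N+3$ vertices have two or more children.

Link each vertex $x$ that has children to a child $y$ with the largest $p_y$, and put $r_x=p_y/p_x$. For childless $x$, put $r_x=t/p_x$. The links split $T$ into paths, and along each path the product of the $r_x$ is at most $1$. We have the following lower bounds.
\begin{itemize}
\item For every $x$, $r_x\ge t/\|w\|_\infty\ge c/\sqrt m$.
\item If $x$ is not exceptional, then $r_x\ge1/(2d)$. Indeed, some successor has $|w|\ge p_x/d$; either it belongs to a child, or $p_x\le2dt$.
\item If $x$ is neither exceptional nor open and has one child, then $r_x\ge1.1$ by \eqref{eq:grow}.
\end{itemize}
Multiplying over $x\in T$ gives $1.1^{\,m-2N-6}\le(2d)^{2N+3}(C\sqrt m)^3$. Thus $N\ge2c_1m$ for a constant $c_1>0$. One successor from each of $2\ell$ open vertices gives a fan of height $t/(10d)\ge\tau$, a contradiction.
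\end{proof}

\subsection{Fans are unlikely}

Call a vector $v\in\R^n$ \emph{admissible} for $z$ if $\|v\|\le1$ and
$$(A-z)v=\alpha e_o+r$$
for some vertex $o$, some $\alpha\in\C$ and some $r\in\C^n$ with $\|r\|\le\eta$.

\begin{lemma}\label{lem:fan}
There are constants $\eps_0>0$ and $L\ge1$ such that, for $C_0$ large enough, the following holds with probability at least $1-n^{-31}$. If $z\in\CN$, $\Lambda(z)\le\eps_0$ and $v$ is admissible for $z$, then $Wv$ has no fan of height at least $\tau:=L\sqrt{k/(n\ell)}$.
\end{lemma}

\begin{proof}
{\it Step 1: detaching the fan.} A subtree with marked half-edges can be described by its root and a list that says, for each vertex in breadth-first order, which half-edges lead to children and which are marked. There are at most $nC^m$ descriptions. Fix one of them, a point $z\in\CN$ and the vertex $o$. In all there are at most $C^\ell$ choices. It is therefore enough to bound the probability for each choice by $(C\delta^{1/64})^\ell$, where $\delta>0$ is an arbitrarily small constant and $\eps_0,L,C_0$ depend on $\delta$.

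Reveal the edges of the subtree. This determines $b_1,\dots,b_{2\ell}$. We may condition on the event that none of the $a_i=\pi b_i$ is a revealed or marked half-edge, since otherwise there is no fan with this description. Obtain $\pi'$ from $\pi$ by replacing the edges $\{a_i,b_i\}$ by the edges
$$\{b_{2j-1},b_{2j}\}\quad\text{and}\quad f_j=\{a_{2j-1},a_{2j}\},\qquad 1\le j\le\ell .$$
The matching $\pi$ is determined by $\pi'$ and the sequence $(a_{2j})_{j\le\ell}$. Given $\pi'$, this sequence is uniform among the sequences of half-edges that lie on distinct edges of $\pi'$ and avoid $O(m)$ specified edges. Up to a factor $2$ in probability, we may thus fix $\pi'$ and treat the $a_{2j}$ as independent uniform half-edges.

Call an edge of $\pi'$ \emph{regular} if the four entries of $K'$ on it have modulus at most $c_2\rho$, where $c_2=c_2(d)$ is small. By \eqref{eq:GK}, an endpoint $x$ of a regular edge satisfies
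\begin{equation}\label{eq:regular}
\|G'e_x\|^2=\Im G'_{xx}/\eta\le C\rho/\eta .
\end{equation}
If $\Lambda\le\eps_0$, then $\Lambda'^2\le\eps_0^2+C\ell/k$ by Lemma \ref{lem:lip}. For $\eps_0$ small and $C_0$ large, we therefore need only consider $\pi'$ in which all but a fraction $\delta$ of the edges are regular. Let $\mathcal R=\{j:f_j\text{ is regular}\}$. The probability that $|\mathcal R|<\ell/2$ is at most $2^\ell\delta^{\ell/2}$, so assume that $|\mathcal R|\ge\ell/2$.

{\it Step 2: decoupling.} Suppose that $v$ is admissible and that $w=Wv$ has a fan of height $t\ge\tau$ with our description. Put $y=(1+g\pi')^{-1}\Theta S^Tv$. This vector is supported on the $a_i$ and $b_i$, and $\|y\|_\infty\le Ct/\rho$ by \eqref{eq:real}. As $(A'-A)v=W'^Ty$, we have
\begin{equation}\label{eq:v}
v=G'r+G'(\alpha e_o+W'^Ty),\qquad w=W'v-g(1+g\pi')y .
\end{equation}
Let $y_j$ be the restriction of $y$ to $f_j$, and let $v_j=G'W'^Ty_j$ be its contribution to $v$. By \eqref{eq:K} and \eqref{eq:v},
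$$w(a_{2j})=\big(W'(v-v_j)\big)(a_{2j})+g(1-g^2)(K'y_j)(a_{2j}).$$
For $j\in\mathcal R$ the last term has modulus at most $Cc_2t\le t/2$. Together with \eqref{eq:regular}, this gives
$$\big|\big(W'(v-v_j)\big)(a_{2j})\big|\ge t/2,\qquad \|v_j\|^2\le Ct^2n/k\qquad(j\in\mathcal R).$$

We now use a random splitting, in the spirit of \cite{BT}. Take independent uniform signs $\sigma_j$, $j\in\mathcal R$, and set
$$\tilde v=v+\sum_{j\in\mathcal R}\sigma_jv_j,\qquad U=\{j\in\mathcal R:\sigma_j=-1\}.$$
Given that $j\in U$, the vector $\tilde v$ is distributed symmetrically about $v-v_j$. So the number of $j\in U$ with $|(W'\tilde v)(a_{2j})|\ge t/2$ has mean at least $|\mathcal R|/4$, and it is at least $|\mathcal R|/8$ with probability at least $1/7$. Also $\E\|\tilde v-v\|^2\le Ct^2n\ell/k$, and $t\sqrt{n\ell/k}\ge L\ge1$. Hence we can fix the signs so that
\begin{equation}\label{eq:many}
|(W'\tilde v)(a_{2j})|\ge t/2\ \text{ for at least $\ell/16$ indices }j\in U,\qquad \|\tilde v-G'r\|\le Ct\sqrt{n\ell/k}.
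\end{equation}

The terms $v_j$, $j\in U$, cancel in $\tilde v$. Thus $\tilde v-G'r$ lies in the span of the vectors $G'e_x$, where $x$ is $o$, the vertex of some $b_i$, or an endpoint of some $f_j$ with $j\notin U$. Let $P$ be the orthogonal projection onto this span. It has rank at most $4\ell+1$. Define $M:\C^{2n}\to\C^n$ by
$$M(\zeta_1,\zeta_2)=\sqrt{n\ell/k}\,\Big(\frac4L\,\eta G'\zeta_1+C_1P\zeta_2\Big).$$
For a suitable $C_1=C_1(d)$ we have $2\tilde v/t=M\zeta$ with $\|\zeta_1\|,\|\zeta_2\|\le1/2$. By \eqref{eq:many},
\begin{equation}\label{eq:event}
\text{some $\zeta$ with $\|\zeta\|\le1$ has $|(W'M\zeta)(a_{2j})|\ge1$ for at least $\ell/16$ indices $j\in U$.}
\end{equation}
This event no longer refers to $v$ or $t$.

{\it Step 3: the projection lemma.} Fix one of the $2^\ell$ possible sets $U$ and condition on $(a_{2j})_{j\notin U}$. This determines $M$. For a uniform half-edge $a$, define $\varphi$ by $\varphi^*\zeta=(W'M\zeta)(a)$, and let $\mathcal F$ be the event that $a$ is on a regular edge. In the notation of Lemma \ref{lem:proj}, using \eqref{eq:regular} for the trace,
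$$\|Q\|\le\frac{C\|M\|^2}{n}\le\frac{C\ell}{k},\qquad
\tr Q\le C\,\frac{n\ell}{k}\Big(\frac{\eta\rho}{L^2}+\frac\ell n\Big)=C\ell\Big(\frac1{L^2}+\frac\ell k\Big).$$
For $L$ and $C_0$ large, these are at most $\delta$ and $\delta\ell$. Adding $\ell-|U|$ further copies of $\varphi$, we conclude from Lemma \ref{lem:proj} that \eqref{eq:event} has probability at most $(C\delta^{1/64})^\ell$.
\end{proof}

Let $\CP$ be the intersection of $\CC$ with the event of Lemma \ref{lem:fan}, so that $\P(\CP^c)\le n^{-30}$. For $z\in\CN$, call $\pi$ \emph{good} if $\pi\in\CT\cap\CP$ and $\Lambda(z)\le\eps_0$.

\begin{corollary}\label{cor:bounded}
A good matching satisfies \eqref{eq:bounded}, and hence \eqref{eq:ward}, at $z$.
\end{corollary}

\begin{proof}
We have $(A-z)\Re G=1-i\eta\overline G$ and $(A-z)\Im G=\eta\overline G$. So the real and imaginary parts of $Ge_o$ become admissible after division by $\|Ge_o\|$. Note that
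$$\sqrt m\,\tau\|Ge_o\|\le C\sqrt{\rho\Im G_{oo}},\qquad \sqrt m\,\eta=o(\rho).$$
Put $\Gamma=\|G\|_{\max}$. Lemma \ref{lem:det}, applied to both parts of every column with $\beta_0=\eta\Gamma$ and $\beta_1=1+\eta\Gamma$, gives $\Gamma\le C(\sqrt{\Gamma}+\sqrt m\,\eta\Gamma+1)$. Hence $\Gamma\le C$. For the imaginary part we may take $\beta_1=\beta_0$, and then $\Im G_{oo}\le C\sqrt{\rho\Im G_{oo}}+o(\rho)$. Hence $\Im G_{oo}\le C\rho$.
\end{proof}

\section{Proof of Theorem \ref{thm:green} and the local law}\label{sec:most}

\subsection{A forbidden range for $\Lambda$}

For $z\in\CD$ put $\eps=\eps(z)=\eps_1(C_0\log n/k)^{1/25}$, where $\eps_1\le\eps_0/2$ is a small constant.

\begin{lemma}\label{lem:gap}
If $\eps_1$ is small enough and then $C_0$ is large enough, every $z\in\CN$ satisfies
$$\P\big(\CT\cap\{\eps/2\le\Lambda\le3\eps/4\}\big)\le Cn^{-20}.$$
\end{lemma}

\begin{proof}
Put $\omega=\rho^2/k+n^{-0.9}$. We have $\eps^3k\ge\eps_1^3C_0\log n$ and $\eps\ge\eps_1n^{-1/25}$. With \eqref{eq:rholow}, this gives $\omega\le\eps^3\rho^2$.

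{\it Step 1: tilting.} The possible values of $(\Lambda,\nu)$ on our event are covered by $O(1)$ balls of radius $\eps/100$ centered at such values. Suppose that, for one of the balls, the probability that $\CT$ holds and $(\Lambda,\nu)$ lies in it exceeds $n^{-20}$. We derive a contradiction.

Let $\phi=\phi(\Lambda,\nu)\in[0,1]$ be $100/\eps$-Lipschitz, equal to $1$ on the ball and to $0$ outside the concentric ball of twice the radius. Then $\phi$ is $C\eps^{-2}$-Lipschitz as a function of $(\Lambda^2,\nu)$. Set $F(\pi)=\mathbf 1_{\CT}\,n^{30\phi}$, so that $\E F\ge n^{10}$. Let $\P^*$ be the probability measure with density $F/\E F$, and $\E^*$ its expectation. With $\P^*$-probability $1-O(n^{-10})$,
\begin{equation}\label{eq:typical}
\pi\text{ is good},\qquad 0.48\,\eps\le\Lambda\le\eps,\qquad \nu\text{ lies in a fixed disc of radius }\eps/50 .
\end{equation}

Let $(h_1,h_2)$ be a uniform ordered pair with $h_1\sim h_2$, and let $a_1,a_2$ be uniform half-edges, all three independent of each other and of $\pi$. Obtain $\pi'$ by switching $h_1$ to $a_1$ and then $h_2$ to $a_2$. Under $\P$, the matching $\pi'$ is uniform and independent of $(h_1,h_2)$. The pair $(\pi,\pi')$ is exchangeable, because the order of $h_1,h_2$ is random.

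If $\pi\in\CT\cap\CC$, then with probability $1-O(n^{-0.9})$ the balls of radius $4R$ about the vertices of $h_1,a_1,a_2$ are disjoint trees. In that case $\pi'h_i=a_i$. The switchings turn the union of these trees into another forest, so $\pi'\in\CT$. Also $\P^*(\pi'\notin\CP)\le n^{-10}$, and $\Lambda\le\eps$ implies $\Lambda'\le\eps_0$ by Lemma \ref{lem:lip}. Thus with $\P^*$-probability $1-O(n^{-0.9})$ both matchings are good and $\pi'h_i=a_i$.

When both are good, Corollary \ref{cor:bounded} and the second part of Lemma \ref{lem:lip} give
$$\Big|\log\frac{F(\pi')}{F(\pi)}\Big|\le\frac{C\rho\log n}{\eps^2k}\le\eps\rho .$$
Let $f(\pi)=f(\pi,h_1,h_2)$ be bounded by a constant. We have $\E f(\pi)F(\pi)=\E f(\pi')F(\pi')$. By exchangeability, $F(\pi')$ and $F(\pi)$ have the same integral over the event that the two matchings are not both good. Therefore
\begin{equation}\label{eq:stein}
|\E^*f(\pi)-\E^*f(\pi')|\le C\eps\rho\,\E^*|f(\pi')|+Cn^{-0.9}.
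\end{equation}

{\it Step 2: two edges at a vertex are nearly independent.} Define
$$X=K(\pi h_1,\pi h_2),\qquad D=Y_{\pi h_1}\overline{Y_{\pi h_2}},\qquad \mu=\av{Y_h},\qquad V=\av{|Y_h|^2+|Z_h|^2}$$
for good matchings, and set all four equal to zero otherwise. They are bounded by a constant. Under \eqref{eq:typical},
\begin{equation}\label{eq:V}
\rho^2\Lambda^2\le V\le C\eps^2,\qquad |\mu-\rho\nu|\le\av{|Y_h|\mathbf 1_{|Y_h|>\rho}}\le\eps\sqrt V .
\end{equation}

Let $\xi_i=|Y_{a_i}|+|Z_{a_i}|$. Let $\xi$ be the largest of the numbers $|K(a_i,h)|$, where $i\in\{1,2\}$ and $h$ lies on one of the three switched edges other than that of $a_i$. Given a good $\pi$, the variables $\xi_1,\xi_2$ are independent with second moments at most $2V$, and $\xi$ has second moment $O(\rho^2/k)$ by \eqref{eq:ward}. If both matchings are good, \eqref{eq:res} gives
$$K'(a_i,a_j)=K(a_i,a_j)+O\big((\xi_i+\xi)(\xi_j+\xi)\big),\qquad i,j\in\{1,2\}.$$
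Hence, with $\P^*$-probability $1-O(n^{-0.9})$,
\begin{align*}
X'&=K(a_1,a_2)+O(\xi_1^2+\xi_2^2+\xi^2),\qquad |X'|\le C(\xi_1\xi_2+\xi),\\
D'&=Y_{a_1}\overline{Y_{a_2}}+O(\xi_1^2\xi_2+\xi_1\xi_2^2+\xi^2).
\end{align*}
By \eqref{eq:Krec}, the constant vector is an eigenvector of $K$ with eigenvalue $((d-1)^{-1}+g)^{-1}$, which is $O(1)$ by \eqref{eq:modg}. So $K(a_1,a_2)$ has conditional mean $O(1/n)$. We take expectations, first given $\pi$, use $V\le C\eps^2$, and apply \eqref{eq:stein} to $f=|X|^2$, $X$ and $D$. The result is
\begin{equation}\label{eq:three}
\begin{split}
\E^*|X|^2&\le C\eps\,\E^*V+C\omega,\\
|\E^*X|&\le C(\E^*V+\omega)+C\eps\rho\sqrt{\E^*V+\omega},\\
|\E^*D|&\le\E^*|\mu|^2+C\eps\,\E^*V+C\omega .
\end{split}
\end{equation}

{\it Step 3: the recursion.} If there is no loop at the vertex of $h$, then \eqref{eq:Krec} and its transpose give the exact identities
\begin{equation}\label{eq:exact}
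Y_h=g^2\sum_{h',h''\sim h}K(\pi h',\pi h''),\qquad Z_h=-g\sum_{h'\sim h}K(\pi h',\pi h).
\end{equation}
On $\CC$, at most $n^{0.05}$ vertices have loops. In the first identity, separate the terms with $h'=h''$ and use $|a+b|^2\le\frac32|a|^2+3|b|^2$. Since $|g|^4\le(d-1)^{-2}$,
$$\E^*\av{|Y_h|^2}\le\frac32\Big(\frac{\E^*\av{|Y_h|^2}}{d-1}+|\E^*D|\Big)+C\,\E^*|X|^2+C\omega .$$
The second identity gives $\E^*\av{|Z_h|^2}\le C\,\E^*|X|^2+C\omega$. As $d\ge3$, these two bounds and \eqref{eq:three} imply $\E^*V\le6\,\E^*|\mu|^2+C\eps\,\E^*V+C\omega$. By \eqref{eq:V}, for $\eps_1$ small,
\begin{equation}\label{eq:close}
\E^*V\le15\rho^2\,\E^*|\nu|^2+C\eps^3\rho^2 .
\end{equation}
Since $|\nu|\le\Lambda$, it follows that $\E^*V\le C\eps^2\rho^2$, and then $|\E^*X|\le C\eps^2\rho^2$ by \eqref{eq:three}.

Averaging the first identity in \eqref{eq:exact} yields
$$\big(1-(d-1)g^2\big)\E^*\mu=(d-1)(d-2)g^2\,\E^*X+O(\omega).$$
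By \eqref{eq:stab}, $|\E^*\mu|\le C\eps^2\rho$, and so $|\E^*\nu|\le C\eps^2$ by \eqref{eq:V}. For $\eps_1$ small, the disc in \eqref{eq:typical} therefore lies in $\{|\nu|\le\eps/20\}$. Now \eqref{eq:close} gives $\E^*V\le0.1\,\eps^2\rho^2$, whereas \eqref{eq:typical} and \eqref{eq:V} give $\E^*V\ge0.2\,\eps^2\rho^2$. This is the desired contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:green}}

By \eqref{eq:cycles} and Lemmas \ref{lem:fan} and \ref{lem:gap}, with probability $1-O(n^{-0.9})$ the event $\CT\cap\CP$ holds and $\Lambda\notin[\eps/2,3\eps/4]$ at all points of $\CN$. Denote this event by $\Omega$ and work on it. On $\CD$ we have $\eta\ge1/n$, and by \eqref{eq:K} and \eqref{eq:rholow} the ratio $\Lambda/\eps$ changes by $o(1)$ when $z$ moves by $n^{-4}$. So $\Lambda\ne0.6\,\eps$ throughout $\CD$.

Take $z$ at the top of $\CD$, where $\eta/\rho=(\log n)^{-2/3}$. Let $h$ be at a vertex whose ball of radius $4R$ is a tree, and let $h'\in\{h,\pi h\}$. When \eqref{eq:Krec} is iterated $R$ times, the terms $((J\pi)^jJ)(h,h')$ with $j<R$ vanish. Thus $K(h,h')$ is $(-g)^R$ times a sum of $(d-1)^R$ distinct entries of one column of $K$. By the Cauchy--Schwarz inequality and \eqref{eq:modg},
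$$|K(h,h')|\le\big(|g|\sqrt{d-1}\big)^R\|K\|\le C\eta^{-1}e^{-c(\log n)^{1/3}}.$$
Here $\eta$ and $\rho$ are at least $c(\log n)^{-4/3}$, so this bound and $\CC$ show that $\Lambda=o(1)$ at the top of $\CD$.

To begin the continuity argument we need $\Lambda<0.6\,\eps$ there. The proof of Lemma \ref{lem:gap} uses only that $\eps\le\eps_1$, $\eps^3k\ge\eps_1^3C_0\log n$ and $\eps\ge\eps_1n^{-1/25}$. It therefore applies equally to each of the $O(\log n)$ numbers $(3/2)^j\eps(z)$, $j\ge0$, that do not exceed $\eps_1$. We include the corresponding conclusions in $\Omega$, which does not affect the bound on its probability. The forbidden ranges together cover $[\eps(z)/2,\eps_1/2]$. Hence $\Lambda=o(1)$ forces $\Lambda<0.6\,\eps$ at the top of $\CD$.

By continuity along vertical segments, $\Lambda<0.6\,\eps$ on all of $\CD$. In particular $\pi$ is good at every point of $\CN$. Corollary \ref{cor:bounded} gives \eqref{eq:bounded} on $\CN$, and the bounds extend to $\CD$ because $G$ is $n^2$-Lipschitz there. \qed

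\subsection{Proof of Theorem \ref{thm:local}}

Let $s_n=\frac1n\tr G$. On $\Omega$, use \eqref{eq:GK} for the edges on which all entries of $K$ have modulus at most $\rho$, and \eqref{eq:bounded} for the others. This gives
\begin{equation}\label{eq:ims}
|\Im s_n-\Im s_d|\le C\Lambda\rho\le C(\log n/k)^{1/25}\rho\qquad(z\in\CD).
\end{equation}
By subdividing $I$, we may assume that $B\log n\le n\mu_d(I)\le2B\log n$. Let $\theta\in(0,1/2)$ be a small constant and $\eta=\theta|I|$. By \eqref{eq:rho}, all points $E+iy$ with $E\in\overline I$ and $\eta\le y\le|I|$ satisfy
$$c\,\theta^{1/2}\mu_d(I)\le\rho|I|\le C\mu_d(I),\qquad k\ge c\,\theta^{3/2}B\log n .$$
So they lie in $\CD$ when $B$ is large in terms of $\theta$. If $P_\eta$ is the Poisson kernel, then
$$|\mathbf 1_I-P_\eta*\mathbf 1_I|(x)\le C\sum_{E\in\partial I}\int_\eta^{|I|}\frac{\eta\,dy}{(x-E)^2+y^2}.$$
Integrate this against the empirical spectral measure and against $\mu_d$, and use \eqref{eq:ims}. We obtain
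$$|N_I-n\mu_d(I)|\le C\Big(\theta\log\frac1\theta+(\theta^{3/2}B)^{-1/25}\Big)n\mu_d(I).$$
Choose $\theta$ small and then $B$ large. \qed

\section{The infinity norm of eigenvectors}\label{sec:vec}

{\it Proof of the upper bound in Theorem \ref{thm:main}.} Work on $\Omega$. Let $u$ be a unit eigenvector whose eigenvalue satisfies $|\lambda|\le E_*+n^{-1/2}$. Choose $z=\lambda+i\eta\in\CD$ with $n\eta\rho=C_0\log n$. By the spectral theorem and \eqref{eq:bounded}, every vertex $x$ satisfies
$$|u(x)|^2\le\eta\Im G_{xx}\le C\eta\rho=\frac{CC_0\log n}{n}.$$
When \eqref{eq:HMY} holds, the only other eigenvalue is $\lambda_1=d$. It is simple and its eigenvector is constant. \qed

\vskip2mm
{\it Proof of Theorem \ref{thm:level}.} Constants may now depend on $\kappa$, and eigenvectors are taken real. Work on $\Omega$, and let $z\in\CN$ be within $n^{-4}$ of the point chosen above. Then $\rho\ge c$, $k\asymp\log n$ and $\eta=O(\log n/n)$. The vector $v=u/2$ is admissible for $z$ with $\alpha=0$. By Lemmas \ref{lem:fan} and \ref{lem:det}, with $\beta_0=\beta_1=\eta$, the function $Wv$ has no $t_0$-tree with $m$ vertices, where $t_0=O(n^{-1/2})$. By \eqref{eq:real}, a connected set of $m$ vertices on which $|u|\ge B/\sqrt n$ carries a $(cB/\sqrt n)$-tree with $m$ vertices, namely a spanning tree rooted at one of its leaves. For $B$ large this is impossible. Since $m\le\log n$, the theorem follows. \qed

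\appendix

\section{Proof of the lower bound in Theorem \ref{thm:main}}

Put $\theta=c_3\sqrt{\log n/n}$, with $c_3>0$ small, and write $u=u_2$. Let $\mathcal E$ be the event that $\Omega$ and \eqref{eq:HMY} hold and $\|u\|_\infty\le\theta$. It suffices to show that $\P(\mathcal E)=o(1)$ in the configuration model. We resample the boundary of a neighborhood of a random half-edge $h$, as in \cite{BHY}. On $\mathcal E$, this has a fair chance of making $h$ one of very few peaks of the new graph. That is incompatible with $h$ being independent of the new graph, unless $\mathcal E$ is rare.

{\it The Green function near the edge.} Let $\eta=n^{-0.7}$. Let $\mathcal Z$ be the set of $z=E+i\eta$ with $E\in\eta\mathbb Z$ and $|E-E_*|\le2n^{-0.66}$, so that $|\mathcal Z|=O(n^{0.04})$. For such $E$ and $n^{-0.65}\le y\le n^{-1/3}$, the point $E+iy$ is in $\CD$ and has $\rho\asymp\sqrt y$. The function $y\Im G_{xx}(E+iy)$ is increasing. So on $\Omega$,
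\begin{equation}\label{eq:edgeim}
\Im G_{xx}(E+iy)\le C\big(\sqrt y+n^{-0.975}/y\big),\qquad 0<y\le n^{-1/3}.
\end{equation}
Since $\|\partial_yG\|_{\max}\le\max_x\Im G_{xx}/y$, the entries of $G$, and hence those of $K$, change by $O(n^{-1/6})$ as $y$ decreases from $n^{-1/3}$ to $\eta$. At $y=n^{-1/3}$, Theorem \ref{thm:green} gives $\Lambda^2\le n^{-1/30}$. Thus on $\Omega$, for all $z\in\mathcal Z$,
\begin{equation}\label{eq:edge}
\|K\|_{\max}\le C,\qquad \max_x\|Ge_x\|^2\le n^{1/2},
\end{equation}
and $|Y_a|+|Z_a|\le Cn^{-1/6}$ for all but a fraction $n^{-1/30}$ of the half-edges $a$.

For $\pi\in\mathcal E$, choose $z\in\mathcal Z$ with $|E-\lambda_2|\le\eta$. All other eigenvalues are at distance at least $y_0/2$ from $E$, where $y_0=n^{-0.67}$. By \eqref{eq:edgeim},
\begin{equation}\label{eq:flat}
\eta^2\|Ge_x\|^2\le u(x)^2+\frac{C\eta^2}{y_0}\Im G_{xx}(E+iy_0)\le4\theta^2\qquad\text{for all }x.
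\end{equation}

{\it Resampling.} Choose $r$ with $s:=(d-1)^r\asymp\log^3n$. Let $h$ be a uniform half-edge. Reveal the edges on the chains of successors of length at most $r-1$ that start from $h$. If they do not form a tree, put $\pi'=\pi$. Otherwise let $b_1,\dots,b_s$ be the unrevealed half-edges at the vertices of depth $r-1$. Switch each $b_i$ in turn to an independent uniform half-edge $a_i$, doing nothing if $a_i$ is on a revealed edge. The resulting matching $\pi'$ is uniform and independent of $h$.

Fix $\pi\in\mathcal E$. By $\CC$, \eqref{eq:edge} and Markov's inequality, the following holds with probability $1-O(s\,n^{-1/30})$: we have $\pi'b_i=a_i$ for all $i$, and $|K(a_i,h')|\le Cn^{-1/6}$ for all $i$ and all half-edges $h'$ on the switched edges.

Let $w=Wu$. The variables $w(a_i)$ are independent and bounded by $2\theta$. They have mean zero, because $u$ is orthogonal to the constants, and their real or imaginary parts have variance $\asymp1/n$. By Kolmogorov's converse exponential inequality \cite[Lemma 8.1]{LT}, a sum of independent centered variables, each bounded by $\beta$ times the standard deviation $\sigma$ of the sum, exceeds $x\sigma$ with probability at least $e^{-x^2}$ when $x\to\infty$ and $x\beta\to0$. Hence, if $c_3$ is small,
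\begin{equation}\label{eq:dev}
\Big|\sum_{i\le s}w(a_i)\Big|\ge13\,\theta\sqrt s
\end{equation}
with probability at least $n^{-0.01}$. So \eqref{eq:dev} and the event of the previous paragraph hold together with probability at least $n^{-0.01}/2$. Assume that they do, and that $\pi'\in\Omega$.

{\it The new graph has a peak at $h$.} Put $\tilde u=G'(A-z)u=(\lambda_2-z)G'u$ and $\tilde w=W'\tilde u$. By \eqref{eq:NB}, $(1+gJ\pi')\tilde w=(1+gJ\pi)w$. With \eqref{eq:Krec} and \eqref{eq:res}, this gives
$$\tilde w=w-gK'\Theta w=w-gK\Theta(1-gK'\Theta)w .$$
Therefore $|\tilde w(a_i)-w(a_i)|\le Cs^2n^{-1/6}\theta$. By \eqref{eq:modg} and \eqref{eq:rho}, $|g|^r=(1+o(1))s^{-1/2}$. Iterating \eqref{eq:rec} $r$ times in $\pi'$, we find
$$|\tilde w(h)|=|g|^r\Big|\sum_{i\le s}\tilde w(a_i)\Big|+O(s\eta\theta)>12\,\theta .$$
So $|\tilde u(x)|>6\theta$ at an endpoint $x$ of the edge $\{h,\pi'h\}$. As $|\tilde u(x)|\le\sqrt2\,\eta\|G'e_x\|$, this endpoint belongs to the set
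$$\mathcal L_z(\pi')=\{x:\ \eta\|G'(z)e_x\|>4\theta\}.$$

{\it The new graph has few peaks.} The identity $G'e_x=Ge_x-G(A'-A)G'e_x$ and \eqref{eq:flat} give
$$\eta\|G'e_x\|\le2\theta\big(1+\|(A'-A)G'e_x\|_1\big).$$
By \eqref{eq:edge} for $\pi'$, we have $\sum_x\|(A'-A)G'e_x\|_1^2\le Cs^2n^{1/2}$. Hence $|\mathcal L_z(\pi')|\le n^{0.6}$.

Let $\mathcal L(\pi')$ be the union of those sets $\mathcal L_z(\pi')$, $z\in\mathcal Z$, that have at most $n^{0.6}$ elements. It depends only on $\pi'$ and has $O(n^{0.64})$ elements. Since $h$ is independent of $\pi'$, the edge $\{h,\pi'h\}$ meets it with probability $O(n^{-0.36})$. We conclude that
$$\tfrac12n^{-0.01}\,\P(\mathcal E)\le Cn^{-0.36}+\P(\pi'\notin\Omega),$$
and so $\P(\mathcal E)=o(1)$. \qed

\end{document}
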